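# Carathéodory Hyperbolic Coverings of Compact Complex Manifolds Are Stein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a regular covering of a compact complex manifold is Stein if its bounded holomorphic functions, or merely its Lipschitz holomorphic functions, separate points locally. This establishes the Shafarevich conjecture for Carathéodory hyperbolic manifolds, with no assumption on the fundamental group. In the bounded case the covering is also hyperconvex, and functions of exponential growth embed it properly in some $\mathbb C^N$. Finally, we construct a bounded domain in $\mathbb C^2$ which is complete but not finitely compact for the Carathéodory distance. This construction uses the Banach-valued Cartan Theorem B, as in Brudnyi's method for holomorphic functions of slow growth on coverings.

## 1. Introduction.

Let $M$ be a compact complex manifold of dimension $n\ge1$, and let
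$$r:M'\to M \tag{1.1}$$
be a regular covering with deck group $G$. (All manifolds are connected.) The Shafarevich conjecture [Sh] is the assertion that the universal covering of a projective $M$ is holomorphically convex. It holds when $\pi_1(M)$ is linear, see [E], [EKPR]. We study it under a function-theoretic hypothesis instead.

Coverings are also studied in [Br], where the base is a relatively compact domain in a Stein manifold. There Brudnyi approximates the distance function of a covering, up to a bounded error, by a holomorphic function. He replaces the distance by a constant on every sheet and treats the infinitely many discrepancies as one cocycle with values in a Banach bundle. The Banach-valued Cartan Theorem B then removes all of them at once.

Over a compact base Theorem B is not available. We too replace the distance locally by constants, but absorb the discrepancies by another Hilbert-valued holomorphic object, the reproducing kernel of a space of functions of slow growth. This kernel controls all $G$-translates of a given function simultaneously.

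To state the problems we need some definitions. A family $\mathcal F$ of holomorphic functions on a manifold $Y$ *has discrete fibres* if every $x\in Y$ is isolated in the set
$$\{y\in Y:\ f(y)=f(x)\ \text{ for all } f\in\mathcal F\}.$$
Let $\mathcal F_b(Y)$ consist of the holomorphic functions with $|f|\le1$. The Carathéodory pseudodistance $c_Y$ is given by
$$\tanh c_Y(x,y)=\sup\{|f(y)|:\ f\in\mathcal F_b(Y),\ f(x)=0\}. \tag{1.2}$$
Following [Ko], we call $M$ *Carathéodory hyperbolic* if $c_Y$ is a distance for some covering $Y$ of $M$.

Suppose that $c_Y$ is a distance. Then $Y$ is *$c$-complete* if every $c_Y$-Cauchy sequence converges in the manifold topology. It is *$c$-finitely compact* if all $c_Y$-balls of finite radius are relatively compact. The second property implies the first. A Stein manifold is *hyperconvex* if it carries a negative continuous plurisubharmonic function tending to $0$ at infinity.

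The following results are classical.

**Theorem A.**

(a) [Sie] *A bounded domain in $\mathbb C^n$ that regularly covers a compact manifold is Stein.*

(b) [Ko] *A $c$-finitely compact manifold is convex with respect to bounded holomorphic functions.*

(c) [St] *A covering of a Stein manifold is Stein.*

Part (a) was extended in [I] to domains in Stein manifolds that cover compact Kähler manifolds. For hyperconvex versions of (a) and (c) see [Y] and [V]. Bounded holomorphic or plurisubharmonic functions on $M'$ are also known to yield positivity of the canonical bundle of $M$, see [W], [Ki], [BD].

We consider two problems connected with Theorem A.

**1.** Is the universal covering of a compact Carathéodory hyperbolic manifold Stein?

**2.** Is every $c$-complete domain in $\mathbb C^n$, or every $c$-complete manifold, $c$-finitely compact?

Problem 1 contains the Carathéodory hyperbolic case of the Shafarevich conjecture. The convexity results above need an ambient Stein manifold, an intermediate Stein covering, a completeness hypothesis, or a linear group. Problem 2 has a positive answer for plane domains [Se], [Sib] and a negative one for singular spaces [JPV]. It is listed as open in [JP]. We know of no earlier solution of either problem.

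We answer the first question affirmatively and the second negatively.

## 2. Formulation of Main Results.

**2.1.** Fix a Hermitian metric on $M$. Let $\omega$, $dV$ and $d$ be the fundamental form, volume form and path metric of its pullback to $M'$. Fix $o\in M'$ and put $d_o=d(o,\cdot)$. We write $\mathcal F_b=\mathcal F_b(M')$ and
$$\mathcal F_{Lip}=\{f\in\mathcal O(M'):\ |f(x)-f(y)|\le d(x,y)\ \text{ for all } x,y\}.$$
By the Cauchy inequalities, $\mathcal F_b\subset C\mathcal F_{Lip}$ for some $C$. So if $\mathcal F_b$ has discrete fibres, then so does $\mathcal F_{Lip}$.

**Theorem 2.1.** *If $\mathcal F_{Lip}$ has discrete fibres, then $M'$ is Stein.*

Here $M$ need not be Kähler, and $G$ is arbitrary.

**Corollary 2.2.** *The universal covering of every compact Carathéodory hyperbolic manifold is Stein.*

**Remark 2.3.** (1) Lipschitz functions cannot be replaced by functions of exponential growth. The coordinates on the covering $\mathbb C^2\setminus\{0\}$ of a Hopf surface have exponential growth in $d_o$, and this covering is not Stein.

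(2) Even if $\mathcal F_b$ has discrete fibres, $M'$ need not be convex with respect to bounded functions. Let $p:M\to M_0$ be a double covering, with branch points, of a compact Riemann surface of genus at least $2$. Then $p_*:\pi_1(M)\to\pi_1(M_0)$ is onto and $b_1(M)>b_1(M_0)$. So some homomorphism $\chi:\pi_1(M)\to\mathbb Z$ is nontrivial on $\ker p_*$. Let $M'$ correspond to $\ker p_*\cap\ker\chi$.

The lift of $p$ is a nonconstant map of $M'$ to the unit disc, so $\mathcal F_b$ has discrete fibres. But $G$ has infinite centre, and bounded holomorphic functions on a regular covering of a compact manifold are invariant under the centre [Li]. Thus the hull of a point with respect to them is not compact.

**2.2.** For bounded functions we obtain two stronger conclusions. The first is a counterpart of [Br, Theorem 2.1] over a compact base.

**Theorem 2.4.** *If $\mathcal F_b$ has discrete fibres, then there are a proper holomorphic embedding $F:M'\to\mathbb C^N$, for some $N$, and constants $a,C>0$ such that*
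$$C^{-1}e^{d_o(x)}\le 1+|F(x)|\le Ce^{a\,d_o(x)},\qquad x\in M'.$$

**Theorem 2.5.** *If $\mathcal F_b$ has discrete fibres, then $M'$ is hyperconvex.*

Both theorems apply to the universal coverings in Corollary 2.2.

**2.3.** Our last result answers Problem 2.

**Theorem 2.6.** *For every $n\ge2$ there is a bounded domain in $\mathbb C^n$ which is $c$-complete but not $c$-finitely compact.*

By [Se] and [Sib], the restriction on $n$ is necessary.

## 3. Preliminary Results.

**3.1.** We use four known theorems. We abbreviate "plurisubharmonic" to "psh" and write $bU$ for the boundary of $U$.

*Grauert's theorem* [G]. A complex manifold with a smooth strictly psh exhaustion function is Stein.

*Richberg's theorem* (see [D2, Ch. I, §5]). Let $w$ be continuous and let $i\partial\bar\partial w\ge2\omega$, where $\omega$ is a Hermitian form. Then there is a smooth $u$ with $|u-w|\le1$ and $i\partial\bar\partial u\ge\omega$.

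*The $L^2$ estimate* ([D1], applied to the anticanonical bundle). Let $Y$ be a Stein manifold with a Kähler form $\omega'$ and a smooth volume form $dV$. Let $\Psi\in L^1_{loc}(Y)$ satisfy
$$i\partial\bar\partial\Psi+\operatorname{Ric}(dV)\ge\omega'. \tag{3.1}$$
Then for every $\bar\partial$-closed $(0,1)$-form $\theta$ there is a solution of $\bar\partial v=\theta$ with
$$\int_Y|v|^2e^{-\Psi}dV\le C\int_Y|\theta|^2_{\omega'}e^{-\Psi}dV,$$
provided that the right side is finite. The constant depends only on $\dim Y$.

*Bungart's theorem* [Bu]. Let $X$ be a closed analytic subset of a Stein manifold $Y$. If a map from $X$ to a Banach space extends holomorphically near each point of $X$, then it extends holomorphically to $Y$.

**3.2.** Since $M$ is compact, there is $\kappa>0$ with
$$\operatorname{Vol}\{d_o\le t\}\le Ce^{\kappa t},\qquad t\ge0. \tag{3.2}$$
Also, each $x\in M'$ is the centre of a holomorphic chart $z_x$ onto the unit ball of $\mathbb C^n$ in which $\omega$ is comparable with the Euclidean form, uniformly in $x$.

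For $\beta>0$ let $H_\beta$ be the Hilbert space of holomorphic functions on $M'$ with
$$\|f\|_\beta^2=\int_{M'}|f|^2e^{-\beta d_o}dV<\infty .$$
This is the analogue of the space $H^2_\psi$ of [Br] for $\psi=e^{-\beta d_o}$. The Cauchy inequalities in the charts $z_x$ give
$$|f(x)|+|df(x)|\le C(\beta)\,e^{\beta d_o(x)/2}\|f\|_\beta. \tag{3.3}$$

Put $\alpha=\kappa+1$. By (3.2), we may multiply $dV$ by a constant so that $\int(1+d_o)^2e^{-\alpha d_o}dV=1$. Then
$$\|1\|_\alpha\le1,\qquad \|f-f(o)\|_\alpha\le1\quad\text{for all } f\in\mathcal F_{Lip}. \tag{3.4}$$
Let $K_x\in H_\alpha$ represent evaluation at $x$, and put $K(y,x)=K_x(y)$. The function $K(y,y)=\sup_{\|f\|_\alpha\le1}|f(y)|^2$ is continuous. By (3.3) and (3.4),
$$1\le K(y,y)\le Ce^{\alpha d_o(y)}. \tag{3.5}$$

To each of our two families we attach functions $\Lambda$ and $h_x$, $x\in M'$:
$$
\begin{array}{lll}
\mathcal F=\mathcal F_{Lip}:&\Lambda(y)=K(y,y),& h_x(y)=2\operatorname{Re}K(y,x)-K(x,x);\\[4pt]
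\mathcal F=\mathcal F_b:&\Lambda(y)=\log K(y,y),\quad& h_x(y)=\log\big(|K(y,x)|^2/K(x,x)\big).
\end{array} \tag{3.6}
$$
In both cases $\Lambda$ is continuous and nonnegative. The function $h_x$ is psh, is continuous as a map to $[-\infty,\infty)$, and satisfies $h_x(x)=\Lambda(x)$.

**Lemma 3.1.** *In both cases, for all $f\in\mathcal F$ and $x,y\in M'$,*
$$h_x(y)\le\Lambda(y)-\tfrac14|f(y)-f(x)|^2 .$$

The second case is a two-point form of Lu's comparison of the Bergman and Carathéodory metrics [Lu].

**Proof.** If $f\in\mathcal F_{Lip}$, then by (3.4)
$$|f(y)-f(x)|^2=|\langle f-f(o),K_y-K_x\rangle|^2\le\|K_y-K_x\|_\alpha^2=\Lambda(y)-h_x(y).$$

If $f\in\mathcal F_b$, put $g=(f-f(x))/2$. Then $gK_y$ is orthogonal to $K_x$, and $\|gK_y\|_\alpha^2\le K(y,y)$. In the product $\langle gK_y,K_y\rangle=g(y)K(y,y)$ we may therefore replace the second factor by its component orthogonal to $K_x$. This gives
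$$|g(y)|^2K(y,y)^2\le K(y,y)\left(K(y,y)-\frac{|K(y,x)|^2}{K(x,x)}\right).$$
Hence $h_x(y)\le\Lambda(y)+\log(1-|g(y)|^2)\le\Lambda(y)-|g(y)|^2$. $\square$

**3.3.** Let $\mathcal F$ be $\mathcal F_{Lip}$ or $\mathcal F_b$, and assume that it has discrete fibres. The action of $G$ makes this property uniform.

**Lemma 3.2.** *There are constants $\delta\in(0,1)$ and $R,c_0>0$ with the following property. Every $x\in M'$ has an open neighbourhood $U_x$ of diameter at most $R$ such that*

(1) *for each $y\in bU_x$, some $f\in\mathcal F$ satisfies $|f(y)-f(x)|\ge\delta$;*

(2) *some function $\sigma_x$, smooth near $\overline U_x$, satisfies $0\le\sigma_x\le c_0$ and $i\partial\bar\partial\sigma_x\ge2\omega$ on $\overline U_x$.*

**Proof.** For $p\in M'$ choose a ball $W_p$ centred at $p$ and relatively compact in a chart, whose closure meets the fibre of $p$ only at $p$. By compactness of $bW_p$, there are $f_1,\dots,f_l\in\mathcal F$ and $\delta_p\in(0,1)$ with
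$$\max_j|f_j-f_j(p)|\ge2\delta_p\quad\text{on } bW_p.$$
Let $W'_p=\{x\in W_p:\max_j|f_j(x)-f_j(p)|<\delta_p\}$. For $x\in W'_p$ the set $W_p$ satisfies (1) with $\delta_p$. A multiple of the squared norm of the coordinates satisfies (2), with a constant depending on $p$.

Finitely many of the sets $r(W'_p)$ cover $M$. Since $r$ is regular, the $G$-translates of the corresponding $W'_p$ cover $M'$. Given $x$, choose such a translate $gW'_p\ni x$ and put $U_x=gW_p$. The lemma follows because $\mathcal F$ and $\omega$ are $G$-invariant. $\square$

The next lemma is a form of the usual patching of psh functions by maxima.

**Lemma 3.3.** *Let $E\subset M'$ be closed, let $\lambda:M'\to\mathbb R$ be continuous, and let $\tau,\tau'>0$. Suppose that for every $x\in E$ we are given a continuous function $w_x:\overline U_x\to[-\infty,\infty)$, psh in $U_x$, such that*
$$w_x(x)\ge\lambda(x),\qquad w_x\le\lambda+\tau'\ \text{ on } E\cap U_x,\qquad w_x\le\lambda-\tau\ \text{ on } E\cap bU_x .$$
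*Then there is a continuous function $w$ on $E$ with $\lambda-\tau\le w\le\lambda+\tau'$ and the following property. Near each $y\in E$ it is the maximum of finitely many $w_x$ with $y\in U_x$. In particular, $w$ is psh in the interior of $E$.*

**Proof.** The set $V_x=\{y\in E\cap U_x: w_x(y)>\lambda(y)-\tau/2\}$ is a neighbourhood of $x$ in $E$. Cover each compact set $E\cap\{m\le d_o\le m+1\}$, $m=0,1,\dots$, by finitely many $V_x$ with $x$ in that set. Let $\Sigma$ be the set of all chosen centres. Since the diameters are bounded, the family $\{U_x\}_{x\in\Sigma}$ is locally finite. Put
$$w(y)=\max\{w_x(y):\ x\in\Sigma,\ y\in U_x\},\qquad y\in E.$$
Then $\lambda-\tau/2<w\le\lambda+\tau'$.

Fix $y\in E$. If $y\in bU_x$, then $w_x<\lambda-\tau/2$ near $y$, so $w_x$ does not affect the maximum there. If $y\notin\overline U_x$, then $w_x$ does not occur near $y$. Only the finitely many $x\in\Sigma$ with $y\in U_x$ remain. $\square$

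## 4. Proofs of Theorem 2.1 and Corollary 2.2.

The following statement takes the place of [Br, Theorem 2.1].

**Proposition 4.1.** *Let $\mathcal F$ be $\mathcal F_{Lip}$ or $\mathcal F_b$, assume that it has discrete fibres, and define $\Lambda$ by (3.6). For every uniformly continuous $\phi:M'\to\mathbb R$ there are constants $A,C>0$ and a smooth function $u$ on $M'$ such that*
$$i\partial\bar\partial u\ge\omega,\qquad |u-A\Lambda-\phi|\le C .$$

**Proof.** Since $d$ is a path metric, there is $c_1$ such that $|\phi(y)-\phi(x)|\le c_1$ whenever $d(x,y)\le R$. Put $A=4(c_0+c_1+1)/\delta^2$ and $\lambda=A\Lambda+\phi$. On $\overline U_x$ we replace $\phi$ by the constant $\phi(x)$ and define
$$w_x=Ah_x+\phi(x)+\sigma_x .$$
This function is psh in $U_x$, and $w_x(x)\ge\lambda(x)$. By Lemma 3.1, $w_x\le\lambda+c_0+c_1$ on $\overline U_x$. By Lemmas 3.1 and 3.2,
$$w_x\le\lambda+c_0+c_1-A\delta^2/4=\lambda-1\quad\text{on } bU_x .$$

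Lemma 3.3 with $E=M'$ now gives a continuous function $w$ such that $w-\lambda$ is bounded. Each $w_x$ satisfies $i\partial\bar\partial w_x\ge2\omega$. This inequality passes to finite maxima, as one sees by approximating $2\omega$ from below, on small balls, by forms with constant coefficients. Thus $i\partial\bar\partial w\ge2\omega$, and Richberg's theorem provides $u$. $\square$

**Proof of Theorem 2.1.** Apply Proposition 4.1 with $\mathcal F=\mathcal F_{Lip}$ and $\phi=d_o$. Since $\Lambda\ge0$, we have $u\ge d_o-C$. The metric $d$ is complete, so $u$ is a smooth strictly psh exhaustion function. By Grauert's theorem, $M'$ is Stein. $\square$

Absorbing a distance-like function into a uniformly positive Levi form is a known device, see [N], [E]. The point here is the construction of $\Lambda$.

**Proof of Corollary 2.2.** Let $Y$ be a covering of $M$ on which bounded holomorphic functions separate points, and let $M'$ be the universal covering. The pullbacks of these functions to $M'$ have discrete fibres, namely the fibres of $M'\to Y$. Hence $\mathcal F_b$ and $\mathcal F_{Lip}$ have discrete fibres, and Theorem 2.1 applies. $\square$

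## 5. Proof of Theorem 2.4.

Apply Proposition 4.1 with $\mathcal F=\mathcal F_b$ and $\phi=d_o$. Now $\Lambda\le\alpha d_o+C$ by (3.5). After adding a constant to $u$ we have, for some $A_1\ge1$,
$$d_o\le u\le A_1(1+d_o),\qquad \omega':=i\partial\bar\partial u\ge\omega. \tag{5.1}$$
In particular, $M'$ is Stein and $\omega'$ is a Kähler form on it.

(A) We first construct sufficiently many functions of exponential growth.

Fix a smooth function $0\le\chi\le1$ with compact support in the unit ball, equal to $1$ for $|z|\le1/2$. Put $\chi_x=\chi\circ z_x$ and $\ell_x=(n+1)\chi_x\log|z_x|^2$, both extended by zero. Then $\ell_x\le0$ and $i\partial\bar\partial\ell_x\ge-C\omega$, uniformly in $x$. Also $\operatorname{Ric}(dV)\ge-C\omega$. So we can fix $k\ge4$ such that all the weights
$$ku+\ell_x,\qquad ku+\ell_x+\ell_y\qquad(x,y\in M')$$
satisfy (3.1). Let $\mathcal E$ be the Hilbert space of holomorphic functions with $\int|f|^2e^{-ku}dV<\infty$, and let $\{e_j\}$ be an orthonormal basis of it.

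Let $x\ne y$, and let $g$ be smooth, compactly supported, and holomorphic near $x$ and $y$. Solve $\bar\partial v=\bar\partial g$ with the weight $ku+\ell_x+\ell_y$. The solution is holomorphic near $x$ and $y$. Integrability forces it to vanish there to order at least two. So $g-v$ belongs to $\mathcal E$ and has the same $1$-jets as $g$ at $x$ and $y$. Thus $\mathcal E$ separates points and tangent vectors.

Next take $g=\chi_x$ and the weight $ku+\ell_x$. The function $\ell_x$ is uniformly bounded on the support of $\bar\partial\chi_x$. By (5.1) we obtain $f\in\mathcal E$ with
$$f(x)=1,\qquad \|f\|_{\mathcal E}^2\le Ce^{-kd_o(x)}.$$
On the other hand, $\mathcal E$ embeds continuously in $H_{kA_1}$, again by (5.1). Together with (3.3), these facts give
$$C^{-1}e^{4d_o(x)}\le\sum_j|e_j(x)|^2\le Ce^{kA_1d_o(x)}. \tag{5.2}$$
Put $\beta=kA_1+\kappa+1$. By (3.2) and (5.2), $\sum_j\|e_j\|_\beta^2<\infty$.

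(B) We now select finitely many functions at random.

Fix an integer $N$ with $2N>\kappa+2n\beta$. Then $N>2n$. Let $\xi_j$ be independent random vectors in $\mathbb C^N$ with density $\pi^{-N}e^{-|\xi|^2}$. The series
$$F=\sum_j\xi_je_j$$
converges in mean square in $(H_\beta)^N$. By (3.3), almost surely
$$|F|+|dF|\le C_F\,e^{\beta d_o/2} \tag{5.3}$$
with a finite constant $C_F$. This is the required upper bound.

Let $T$ be a continuous linear functional on $H_\beta$, and put $s(T)^2=\sum_j|Te_j|^2$. Applied to $F$ componentwise, $T$ gives a vector distributed as $s(T)\xi_1$. Hence, if $s(T)>0$,
$$\mathbb P\{|TF|\le t\}\le\big(t/s(T)\big)^{2N}. \tag{5.4}$$

In the shell $\{m\le d_o\le m+1\}$ choose a maximal $e^{-\beta m}$-separated set. By (3.2) it has at most $Ce^{(\kappa+2n\beta)m}$ points. At each of these points, (5.2) and (5.4) show that $|F|\le2e^m$ has probability at most $Ce^{-2Nm}$. By the choice of $N$ and the Borel–Cantelli lemma, almost surely $|F|>2e^m$ at all these points once $m$ is large. By (5.3), it follows that
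$$|F|\ge2e^m-C'_Fe^{-\beta m/2}\ge e^m$$
on the whole shell for large $m$. This gives the lower bound, and so $F$ is proper.

Finally, we use the standard net argument to show that $F$ is almost surely an injective immersion. Let $Z$ be a compact subset of $\{(x,y):x\ne y\}$, and put $T_{x,y}f=f(x)-f(y)$. By (A), the continuous function $s(T_{x,y})$ has a positive lower bound on $Z$. For small $\varepsilon$, the set $Z$ has an $\varepsilon$-net of at most $C\varepsilon^{-4n}$ points.

Fix $Q>0$. If $\|F\|_\beta\le Q$ and $T_{x,y}F=0$ somewhere on $Z$, then $|T_{x,y}F|\le CQ\varepsilon$ at some point of the net. By (5.4), this event has probability $O(\varepsilon^{2N-4n})$. Letting $\varepsilon\to0$ shows that its probability is zero. Countably many choices of $Q$ and $Z$ prove that $F$ is almost surely injective.

The same argument applies to the functionals $f\mapsto df(\zeta)$, where $\zeta$ ranges over the unit tangent bundle, which has real dimension $4n-1$. So $F$ is almost surely an immersion. $\square$

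## 6. Proof of Theorem 2.5.

**Lemma 6.1.** *Let $Y$ be a complex manifold and $L\subset Y$ a nonempty compact set. There is a continuous psh function $\rho:Y\to[-1,0)$, equal to $-1$ on $L$, with the following property. For every $\eta\in(0,1)$, the restriction of $\mathcal F_b(Y)$ to $\{\rho\le-\eta\}$ is compact in the supremum norm.*

**Proof.** Choose compact sets $L=L_1\subset L_2\subset\cdots$ whose interiors cover $Y$. Put
$$s_j(y)=\sup\{|f(y)|:\ f\in\mathcal F_b(Y),\ |f|\le e^{-j}\text{ on }L_j\},\qquad \rho=\sup_j\frac1j\log s_j .$$
The family defining $s_j$ is equicontinuous and contains the constant $e^{-j}$. So $j^{-1}\log s_j$ is continuous and psh, takes values in $[-1,0]$, and equals $-1$ on $L_j$. Thus $\rho$ is locally a finite maximum, hence continuous and psh. It equals $-1$ on $L$, so it is negative by the maximum principle.

By Montel's theorem, any sequence in $\mathcal F_b(Y)$ has a subsequence $f_i$ converging locally uniformly to some $f\in\mathcal F_b(Y)$. For fixed $j$ and large $i$, the function $(f_i-f)/2$ belongs to the family defining $s_j$. Hence $|f_i-f|\le2e^{-j\eta}$ on $\{\rho\le-\eta\}$, and the convergence is uniform on this set. $\square$

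**Lemma 6.2.** *Suppose that $\mathcal F_b$ has discrete fibres. Let $L\subset M'$ be a nonempty compact set and let $0<\eta<1/4$. There is a continuous psh function $v\le0$ on $M'$ such that $v\le-1$ on $L$ and $v\ge-10\eta$ outside a compact set.*

**Proof.** Take $\rho$ from Lemma 6.1, and put
$$E=\{\rho\le-\eta\},\qquad \Omega=\{\rho<-\eta\},\qquad \tilde\rho=\rho+2\eta .$$
Then $|\tilde\rho|\le1$. Choose $f_1,\dots,f_m\in\mathcal F_b$ forming a $\delta/4$-net of $\mathcal F_b|_E$, and set $P=m^{-1/2}(f_1,\dots,f_m)$. Then $|P|\le1$. By Lemma 3.2,
$$|P(y)-P(x)|^2\ge\frac{\delta^2}{4m}\qquad\text{for } x\in E,\ y\in E\cap bU_x . \tag{6.1}$$

Put $\tau=\eta\delta^2/(8m)$, so that $\tau\le\eta$, and introduce the slowly varying factor
$$t(y)=\max\{\eta,\ 1-\tau R^{-1}d(y,L)\}.$$
Let $\lambda=t\tilde\rho+\eta|P|^2$. For $x\in E$ define
$$w_x(y)=t(x)\tilde\rho(y)+\eta\big(|P(y)|^2-|P(y)-P(x)|^2\big).$$
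The expression in brackets is pluriharmonic in $y$, so $w_x$ is psh. We have $w_x(x)=\lambda(x)$, and on $\overline U_x$
$$w_x(y)-\lambda(y)\le\tau-\eta|P(y)-P(x)|^2 .$$
By (6.1), the right side is at most $-\tau$ on $E\cap bU_x$. Lemma 3.3 with $\tau'=\tau$ gives a continuous psh function $w$ on $\Omega$ with
$$t\tilde\rho-\eta\le w\le t\tilde\rho+2\eta. \tag{6.2}$$
In particular $w\le3\eta$, since $\tilde\rho<\eta$ on $\Omega$.

Define $\tilde v=\max\{w,4\tilde\rho\}$ on $\Omega$ and $\tilde v=4\tilde\rho$ elsewhere. Then $\tilde v=4\tilde\rho$ on the open set $\{\tilde\rho>3\eta/4\}$, which together with $\Omega$ covers $M'$. So $\tilde v$ is continuous and psh, and $\tilde v\le8\eta$.

On $L$ we have $t=1$ and $\rho=-1$, so $\tilde v\le-1+4\eta$ by (6.2). Outside a compact set we have $t=\eta$, so $\tilde v\ge-2\eta$ there. The function $v=\tilde v-8\eta$ has the required properties. $\square$

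We now prove the theorem. By Theorem 2.1, $M'$ is Stein. Choose nonempty compact sets $L_1\subset L_2\subset\cdots$ whose interiors cover $M'$. Let $v_j$ be given by Lemma 6.2 for $L=L_j$ and $\eta=1/(5j)$. The function
$$\max\{-1,\ \sup_jv_j\}$$
is locally a finite maximum, so it is continuous and psh. It is nonpositive and equals $-1$ on $L_1$, hence it is negative. For each $j$ it is at least $-2/j$ outside a compact set. Thus $M'$ is hyperconvex. $\square$

## 7. Proof of Theorem 2.6.

It suffices to treat $n=2$, since both properties in the theorem are preserved by taking a product with a polydisc. We first construct a curve and then thicken it. The use of discs glued at many points to keep the Carathéodory distance bounded comes from [JPV]. For the thickening we treat all the discs at once, as in [Br], by means of the Banach-valued Theorem B.

(A) *The curve.* Let $\Pi=\{\operatorname{Re}s>0\}$ and
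$$S=\{(s,w):\ s\in\Pi,\ 0<|w|<1\}.$$
This Stein manifold is biholomorphic to a bounded domain in $\mathbb C^2$. Let $d_S$ be the complete distance defined by the product of the Poincaré metrics. Put
$$X_0=\{w=1/4\},\qquad X_k=\{w=e^{-ks}\}\quad(k\ge1),\qquad X=\bigcup_{k\ge0}X_k .$$
The family $\{X_k\}$ is locally finite in $S$, and $X$ is the zero set of the holomorphic function
$$g(s,w)=(w-1/4)\prod_{k\ge1}\big(1-e^{-ks}/w\big).$$
The curves $X_k$ with $k\ge1$ are pairwise disjoint, and each of them meets $X_0$. So $X$ is connected.

Let $\{\mathbf e_k\}$ be the standard basis of $\ell^2$. Define $\Phi:X\to\ell^2$ by
$$\Phi=0\ \text{ on } X_0,\qquad \Phi=\tfrac12(w-1/4)\,\mathbf e_k\ \text{ on } X_k\quad(k\ge1).$$
Near a point of $X_0\cap X_k$ the second formula is valid on both branches. So $\Phi$ extends holomorphically near every point of $X$. By Bungart's theorem it extends to a holomorphic map $\Phi:S\to\ell^2$. Note that $\|\Phi\|\le5/8$ on $X$.

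(B) *The domain.* Let $W$ be the set of $p\in S$ for which some $q\in X$ satisfies
$$d_S(p,q)<1,\qquad\|\Phi(p)-\Phi(q)\|<1/20. \tag{7.1}$$
This is an open neighbourhood of $X$.

**Lemma 7.1.** *There is a holomorphic map $\Xi:S\to\ell^2$ with $\Xi=0$ on $X$ and $\|\Xi\|\ge1$ on $S\setminus W$.*

**Proof.** Exhaust $S$ by holomorphically convex compact sets $L_m\subset\operatorname{int}L_{m+1}$, $m\ge0$, with $L_0=L_1=\emptyset$. The compact sets
$$T_m=L_{m+2}\setminus(W\cup\operatorname{int}L_{m+1})$$
cover $S\setminus W$, and $T_m$ is disjoint from $L_m\cup X$.

Choose finitely many $h_{m,i}\in\mathcal O(S)$ with $|h_{m,i}|\le1/2$ on $L_m$ and $\max_i|h_{m,i}|\ge2$ on $T_m$. For a large integer $l_m$, the sum $\sum_i|g\,h_{m,i}^{l_m}|^2$ is at most $2^{-m}$ on $L_m$ and at least $1$ on $T_m$. Take all the functions $g\,h_{m,i}^{l_m}$ as the coordinates of $\Xi$. $\square$

Put $\Theta=(\Phi,\Xi):S\to\ell^2\oplus\ell^2$. Let $D$ be the connected component of $\{\|\Theta\|<1\}$ that contains $X$. Then $X\subset D\subset W$.

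**Lemma 7.2.** *The domain $D$ is $c$-complete.*

**Proof.** Let $p_j=(s_j,w_j)$ be a $c_D$-Cauchy sequence. Holomorphic maps do not increase the Carathéodory distance. Hence $s_j$ converges in $\Pi$ and $w_j$ converges in $\mathbb C$. Applying the same fact to the functions $\langle\Theta,\mathbf e\rangle$ with $\|\mathbf e\|=1$, we get
$$\|\Theta(p_i)-\Theta(p_j)\|\le2c_D(p_i,p_j),$$
$$\operatorname{artanh}\|\Theta(p_j)\|\le\operatorname{artanh}\|\Theta(p_1)\|+c_D(p_1,p_j).$$
So $\Theta(p_j)$ converges to a vector of norm less than $1$.

Choose $q_j\in X_{k_j}$ related to $p_j$ as in (7.1). The first coordinates of the $q_j$ stay in a compact subset of $\Pi$.

Suppose that $k_j$ is strictly increasing along a subsequence. Along it, the second coordinates of the $q_j$ tend to $0$. The vectors $\Phi(q_j)$ are then mutually orthogonal, and their norms tend to $1/8$. For large distinct indices in this subsequence, (7.1) gives
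$$\|\Phi(p_i)-\Phi(p_j)\|\ge\frac{\sqrt2}{8}-\frac1{10}-o(1).$$
Since $\sqrt2/8>1/10$, this contradicts the convergence of $\Theta(p_j)$.

Thus the $k_j$ are bounded. The points $q_j$, and therefore the points $p_j$, lie in a compact subset of $S$. It follows that $p_j$ converges to some $p\in S$ with $\|\Theta(p)\|<1$. Since $D$ is a component of $\{\|\Theta\|<1\}$, we have $p\in D$. $\square$

(C) *A ball which is not relatively compact.* Put $x_0=(1,1/4)$ and $x_k=(1,e^{-k})$ for $k\ge2$. These points lie in $X$, and the sequence $\{x_k\}$ has no limit point in $S$.

Let $f\in\mathcal F_b(D)$ satisfy $f(x_0)=0$. For $s\in\Pi$ put
$$\varphi_k(s)=f(s,e^{-ks})-f(s,1/4),\qquad B_k(s)=\frac{e^{-ks}-1/4}{1-e^{-ks}/4}.$$
The zeros of $B_k$ are simple and $\varphi_k$ vanishes at them, so $\varphi_k/B_k$ is holomorphic in $\Pi$. Also $|\varphi_k|\le2$.

The function $B_k$ has period $2\pi i/k$. Its modulus tends uniformly to $1$ as $\operatorname{Re}s\to0$ and to $1/4$ as $\operatorname{Re}s\to\infty$. Hence $|B_k|$ is bounded below outside small equal discs around its zeros. By the maximum principle in these discs, $\varphi_k/B_k$ is bounded in $\Pi$. The Phragmén–Lindelöf principle now gives $|\varphi_k|\le2|B_k|$ in $\Pi$.

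Since $0<e^{-k}<1/4$, we obtain
$$|f(x_k)|=|\varphi_k(1)|\le2|B_k(1)|\le\tfrac12 .$$
By (1.2), $c_D(x_0,x_k)\le\operatorname{artanh}(1/2)$ for all $k\ge2$. So $D$ is not $c$-finitely compact. Together with Lemma 7.2, this proves the theorem. $\square$

## References

[BD] S. Boucksom and S. Diverio, A note on Lang's conjecture for quotients of bounded domains. Épijournal Géom. Algébrique 5 (2021).

[Br] A. Brudnyi, Holomorphic functions of slow growth on coverings of pseudoconvex domains in Stein manifolds. arXiv preprint, March 2005.

[Bu] L. Bungart, Holomorphic functions with values in locally convex spaces and applications to integral formulas. Trans. Amer. Math. Soc. 111 (1964).

[D1] J.-P. Demailly, Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète. Ann. Sci. École Norm. Sup. 15 (1982).

[D2] J.-P. Demailly, Complex analytic and differential geometry. Online book.

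[E] P. Eyssidieux, Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe. Invent. Math. 156 (2004).

[EKPR] P. Eyssidieux, L. Katzarkov, T. Pantev and M. Ramachandran, Linear Shafarevich conjecture. Ann. of Math. 176 (2012).

[G] H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds. Ann. of Math. 68 (1958).

[I] S. Ivashkovich, The Hartogs phenomenon for holomorphically convex Kähler manifolds. Math. USSR-Izv. 29 (1987).

[JP] M. Jarnicki and P. Pflug, Invariant distances and metrics in complex analysis. 2nd ed., de Gruyter, 2013.

[JPV] M. Jarnicki, P. Pflug and J.-P. Vigué, An example of a Carathéodory complete but not finitely compact analytic space. Proc. Amer. Math. Soc. 118 (1993).

[Ki] S. Kikuta, Carathéodory measure hyperbolicity and positivity of canonical bundles. Proc. Amer. Math. Soc. 139 (2011).

[Ko] S. Kobayashi, Hyperbolic manifolds and holomorphic mappings. Marcel Dekker, 1970.

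[Li] V. Ya. Lin, Liouville coverings of complex spaces, and amenable groups. Math. USSR-Sb. 60 (1988).

[Lu] Q.-K. Lu (K. H. Look), Schwarz lemma and analytic invariants. Sci. Sinica 7 (1958).

[N] T. Napier, Convexity properties of coverings of smooth projective varieties. Math. Ann. 286 (1990).

[Se] M. A. Selby, On completeness with respect to the Carathéodory metric. Canad. Math. Bull. 17 (1974).

[Sh] I. R. Shafarevich, Basic algebraic geometry. Springer, 1974.

[Sib] N. Sibony, Prolongement des fonctions holomorphes bornées et métrique de Carathéodory. Invent. Math. 29 (1975).

[Sie] C. L. Siegel, Analytic functions of several complex variables. Institute for Advanced Study, 1949.

[St] K. Stein, Überlagerungen holomorph-vollständiger komplexer Räume. Arch. Math. 7 (1956).

[V] V. Vâjâitu, On locally hyperconvex morphisms. C. R. Acad. Sci. Paris Sér. I 322 (1996).

[W] H. Wu, Old and new invariant metrics on complex manifolds. In: Several complex variables (Stockholm, 1987/88), Princeton Univ. Press, 1993.

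[Y] S.-K. Yeung, Geometry of domains with the uniform squeezing property. Adv. Math. 221 (2009).
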